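\documentclass[10pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[top=2.5cm, bottom=2.5cm, left=3.1cm, right=3.1cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\coker}{coker}

\title{On knots with two common surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Two knots in $S^3$ share a slope $r$ if their $r$-surgeries agree as oriented manifolds. Kegel and Piccirillo disproved the folk conjecture that distinct knots share at most one slope. We show that, for each knot, the conjecture fails at only finitely many slopes: given $K$, there is a finite set containing all the shared slopes of every other knot that shares two or more slopes with $K$. The proof extracts from the Heegaard Floer gradings of two surgeries a genus bound that does not depend on the slopes, and then uses geometry to locate the core of a large surgery.
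\end{abstract}
\maketitle

\section{Introduction}
Write $K(r)$ for the result of $r$-surgery on a knot $K\subseteq S^3$. We say that knots $K$ and $K'$ {\em share} the slope $r\in\Q$ if $K(r)\cong K'(r)$.\footnote{The symbol $\cong$ stands for orientation-preserving homeomorphism. Knots are unoriented and considered up to isotopy.} A slope that $K$ shares with no other knot is {\em characterising} for $K$. All slopes are characterising for the unknot \cite{KMOS}, and Lackenby proved that each knot has infinitely many characterising slopes \cite{Lackenby}. Sorya showed that these include all $p/q$ with $|q|$ large \cite{Sorya}, and McCoy showed that they include all but finitely many $p/q$ with $|q|\geq3$ \cite{McCoyHyp,McCoyHFK}. On the other hand, every slope is shared by some pair of distinct knots \cite{HPW}, and every integer slope is shared by some infinite family \cite{AJLO}.

Two conjectures predicted that shared slopes are scarce, and both have turned out to be false. The first, due to Ni and Zhang \cite{NiZhang}, was that a hyperbolic knot shares only finitely many slopes with other knots. Baker and Motegi found a hyperbolic knot for which no integer is characterising \cite{BakerMotegi}. The second was the folk conjecture that two distinct knots share at most one slope. Kegel and Piccirillo constructed, for each integer $n$ with $|n|\geq2$, distinct knots sharing $n+1$, $n+2$, $n+3$ and $2n+2$ \cite{KegelPiccirillo}. They asked whether an infinite family of knots can have several common surgeries, and how closely two knots with more than one common surgery must resemble each other. Neither construction contradicts the following common weakening of the two conjectures.
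\begin{ques}\label{ques:main}
Given a knot $K$, are there only finitely many slopes that $K$ shares with another knot along with a second slope?
\end{ques}
A fixed pair of distinct knots shares only finitely many slopes (see the discussion in \cite{BKM,KegelPiccirillo}). The difficulty in Question~\ref{ques:main} is that the second knot may vary with the slope, as it does in the examples of Baker and Motegi. We answer the question for all knots.
\begin{thm}\label{thm:main}
For every knot $K\subseteq S^3$ there is a finite set $\mathcal F(K)\subseteq\Q$ such that, if $K'\neq K$ shares at least two slopes with $K$, then all the slopes they share lie in $\mathcal F(K)$.
\end{thm}
In other words, one surgery whose slope lies outside $\mathcal F(K)$, together with any second surgery at all, determines $K$. The examples of Baker and Motegi show that the second surgery is needed. Those of Kegel and Piccirillo show that $\mathcal F(K)$ cannot be chosen independently of $K$.

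The main new ingredient is an invariant that can be read off from any two non-zero surgeries. Let $v_s\colon H_*(A_s^+)\to HF^+(S^3)$ be the maps in the mapping cone formula of Ozsv\'ath and Szab\'o, which is recalled below, and set
\[\beta(K)=\sum_{s\geq1}s^2\dim\ker v_s.\]
\begin{thm}\label{thm:genus}
If $K$ and $K'$ share two non-zero slopes, then $\beta(K)=\beta(K')$. If they share any two slopes, then
\[g(K')\leq1+\sqrt{\beta(K)}.\]
\end{thm}
Genus bounds from Heegaard Floer homology were applied to characterising slopes in \cite{NiZhang,McCoyHyp,McCoyHFK}. Those bounds come from a single surgery and need hypotheses on the slope or on the knot. To prove Theorem~\ref{thm:genus} we add up the gradings in a finite-dimensional graded space determined by $HF^+(K(r))$. After normalisation, the sum is an affine function of $1/r$ with gradient $2\beta(K)$. Sums of gradings were used earlier by Hanselman to obstruct cosmetic surgeries \cite{Hanselman}.

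Theorem~\ref{thm:main} is a consequence of Theorem~\ref{thm:genus} and the next result.
\begin{thm}\label{thm:bounded}
Let $K$ be a knot and let $G\geq1$. Only finitely many slopes are shared by $K$ with other knots of genus at most $G$.
\end{thm}
A statement of this kind underlies McCoy's work, in \cite{McCoyHyp} for hyperbolic knots and in \cite[Section~2]{McCoyHFK} more generally. We use his method of bounding slope lengths by the genus, and we analyse JSJ decompositions as in \cite{Lackenby,Sorya,McCoyHFK}. We give a full proof, since we need an arbitrary bound $G$ and must allow integer surgeries on composite knots.

The same arguments restrict the families that Kegel and Piccirillo ask about.
\begin{cor}\label{cor:families}
Let $\mathcal K$ be the set of knots that share two given slopes $p_1/q_1$ and $p_2/q_2$ with $K$.
\begin{enumerate}[(i)]
\item The knots in $\mathcal K$ realise only finitely many bigraded groups $\widehat{HFK}$ with $\Z/2$ coefficients.
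\item If $\max(|p_1|,|p_2|)\geq55\big(1+2\sqrt{\beta(K)}\big)$, then $\mathcal K$ contains only finitely many hyperbolic knots.
\end{enumerate}
\end{cor}
We do not settle their question on infinite families in full. Theorem~\ref{thm:main} gives $\mathcal K=\{K\}$ unless both slopes lie in $\mathcal F(K)$. For the finitely many remaining pairs the slopes may be short, and our argument then gives no bound on the volumes of the knots in $\mathcal K$.

\section{The proof}
Slopes are written $r=p/q$ in lowest terms with $q>0$. The unknot is denoted by $O$, the exterior of a knot $K$ by $E(K)$, and its meridian and longitude by $\mu$ and $\lambda$. The {\em core} of $K(r)$ is the core of the filling solid torus. It generates $H_1(K(r))=\Z/p$.

By the theorem of Gordon and Luecke \cite{GordonLuecke}, a homeomorphism between exteriors of non-trivial knots takes meridian to meridian, and if it preserves orientation then the knots are equal. So to prove that $K=K'$ it is enough to find an orientation-preserving homeomorphism $K(r)\to K'(r)$ taking core to core, up to isotopy.

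\subsection{Gradings in the mapping cone}
We work over $\F=\Z/2$. For a graded vector space $W$, let $P(W)=\sum_m(\dim W_m)t^m$, and let $W[d]$ be $W$ with its gradings raised by $d$. A {\em tower} is a copy of $\F[U,U^{-1}]/U\F[U]$.

Let $C=CFK^\infty(K)$ and $g=g(K)$. For $s\in\Z$, let $A_s$ be the homology of $A_s^+=C\{i\geq0\text{ or }j\geq s\}$. Let $B=HF^+(S^3)$, a tower with lowest grading $0$. There are $\F[U]$-module maps $v_s,h_s\colon A_s\to B$, of degrees $0$ and $-2s$, with the following properties \cite{OSrational,NiWu}.
\begin{enumerate}[(a)]
\item For large $n$, the submodule $T_s=U^nA_s$ is a tower of finite codimension. Its lowest grading is $-2V_s$, for an integer $V_s\geq0$.
\item On $T_s$ the maps $v_s$ and $h_s$ are $U^{V_s}$ and $U^{V_s+s}$.
\item $A_{-s}$ is isomorphic to $A_s[-2s]$. In particular $V_{-s}=V_s+s$.
\item The map $v_s$ is an isomorphism for $s\geq g$. If $g\geq1$, then $v_{g-1}$ is not an isomorphism.
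\end{enumerate}
The last assertion holds because the cone of $v_{g-1}$ has homology $\widehat{HFK}(K,g)$, which is non-zero by \cite{OSgenus}. A superscript $O$ will indicate the corresponding objects for the unknot. We have $A_s^O=T_s^O$ and $V_s^O=\max(-s,0)$.

By (c), $V_s-V_s^O=V_{|s|}$. Hence $U^{V_{|s|}}$ defines a grading-preserving surjection $\pi_s\colon T_s\to A_s^O$, and by (b) we have $v_s=v_s^O\pi_s$ and $h_s=h_s^O\pi_s$ on $T_s$. Put
\[R_s=\ker\pi_s\oplus(A_s/T_s).\]
For $s\geq0$ we have $\dim R_{-s}=\dim R_s=\dim\ker v_s$. Since $v_s$ is onto, (d) shows that $R_s=0$ for $|s|\geq g$ and that
\begin{equation}\label{eq:genus}
g(K)\leq1+\sqrt{\beta(K)}.
\end{equation}

For $p,q>0$, let $d(p,q,j)$, with $j\in\Z/p$, be the correction terms of $O(p/q)$. For $0\leq j<p+q$ they satisfy
\begin{equation}\label{eq:lens}
d(p,q,j)=\frac{(2j+1-p-q)^2}{4pq}-\frac14-d(q,\bar p,\bar\jmath),
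\end{equation}
where bars denote reduction modulo $q$ and $d(1,0,0)=0$; see \cite[Proposition~4.8]{OSabs} and \cite[Section~2]{NiWu}. For $r=p/q\neq0$, define $D_r\colon\Z\to\Q$ by the recursion
\begin{equation}\label{eq:rec}
D_r(j+p)=D_r(j)+2\lfloor j/q\rfloor
\end{equation}
and the following initial values for $0\leq j<|p|$:
\[D_r(j)=d(p,q,j)\ \text{ if }p>0,\qquad D_r(j+p)=1-d(-p,q,j)\ \text{ if }p<0.\]
Set
\[\bA=\bigoplus_{j\in\Z}A_{\lfloor j/q\rfloor}[D_r(j)]\quad\text{and}\quad\bB=\bigoplus_{j\in\Z}B[D_r(j)-1].\]
Let $\Phi\colon\bA\to\bB$ send the $j$th summand to the $j$th summand by $v_{\lfloor j/q\rfloor}$ and to the $(j+p)$th summand by $h_{\lfloor j/q\rfloor}$. By \eqref{eq:rec}, $\Phi$ has degree $-1$. The initial values are the usual normalisation by the unknot. Summed over all spin$^c$ structures, the mapping cone formula reads as follows.
\begin{thm}[{\cite[Theorem~1.1 and Section~7.2]{OSrational}}]\label{thm:cone}
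For $r\neq0$ there is an exact sequence of absolutely graded $\F[U]$-modules
\[0\to\coker\Phi\to HF^+(K(r))\to\ker\Phi\to0.\]
\end{thm}
We need the sum of the shifts over the $q$ copies of $A_s$.
\begin{lem}\label{lem:shift}
For each $r=p/q\neq0$ there is a constant $C_r$ such that, for all $s\in\Z$,
\[\sum_{\lfloor j/q\rfloor=s}D_r(j)=q\left(\frac{s^2}{r}-s\right)+C_r.\]
\end{lem}
\begin{proof}
We claim that
\begin{equation}\label{eq:periodic}
D_r(j)-\frac{(2j+1-p-q)^2}{4pq}
\end{equation}
depends only on $j$ modulo $q$. Suppose that $p>0$, and let $D'(j)$ be the right-hand side of \eqref{eq:lens}, which makes sense for all $j\in\Z$. The function $D'(j+p)-D'(j)-2\lfloor j/q\rfloor$ has period $q$. It vanishes for $0\leq j<q$, because $d(p,q,j+p)=d(p,q,j)$. So $D'$ satisfies \eqref{eq:rec} and has the same initial values as $D_r$. Thus $D'=D_r$, and the claim holds. If $p<0$, then $D_r(j)=1-D_{-r}(j-p)$, since both sides satisfy the same recursion with the same initial values. The claim for $r$ then follows from the claim for $-r$.

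Now write $j=qs+i$ with $0\leq i<q$. Then $2j+1-p-q=(2qs-p)+(2i+1-q)$, and the numbers $2i+1-q$ add up to zero. By the periodicity of \eqref{eq:periodic}, the required sum differs from $(2qs-p)^2/(4p)=q(s^2/r-s)+p/4$ by a quantity independent of $s$.
\end{proof}
Consider the finite-dimensional graded vector space
\[\bR=\bigoplus_{j\in\Z}R_{\lfloor j/q\rfloor}[D_r(j)].\]
The next lemma repackages calculations of Ni and Wu \cite{NiWu} and Gainullin \cite{Gainullin} in a form that is valid for slopes of either sign.
\begin{lem}\label{lem:recover}
For $r\neq0$, the polynomial $P(\bR)$ is determined by $r$ and the oriented manifold $K(r)$.
\end{lem}
\begin{proof}
Let $\bT\subseteq\bA$ be the sum of the towers. The maps $\pi_s$ give a surjection $\pi\colon\bT\to\bA^O$ with $\Phi|_\bT=\Phi^O\pi$, and $\bR=\ker\pi\oplus(\bA/\bT)$. For the unknot, $v_s^O$ is an isomorphism for $s\geq0$ and $h_s^O$ is an isomorphism for $s\leq0$, while the remaining maps are positive powers of $U$. It follows that $\Phi^O$ is surjective for $r>0$ and injective for $r<0$.

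Suppose that $r>0$. Then $\Phi|_\bT$ is surjective, so $HF^+(K(r))=\ker\Phi$ and we have exact sequences
\[0\to\ker\Phi|_\bT\to\ker\Phi\to\bA/\bT\to0,\qquad 0\to\ker\pi\to\ker\Phi|_\bT\to\ker\Phi^O\to0.\]
Therefore $P(\bR)=P(HF^+(K(r)))-P(HF^+(O(r)))$.

Suppose that $r<0$. Then $\Phi|_\bT$ has kernel $\ker\pi$ and cokernel $\coker\Phi^O=HF^+(O(r))$. This gives an exact sequence
\[0\to\ker\pi\to\ker\Phi\to\bA/\bT\to HF^+(O(r))\to\coker\Phi\to0,\]
in which the map out of $\bA/\bT$ has degree $-1$ and the others have degree $0$. Hence
\[P(\bR)=P(\ker\Phi)+t\big(P(HF^+(O(r)))-P(\coker\Phi)\big).\]
The module $\ker\Phi$ is finite-dimensional, so a power of $U$ annihilates it, whereas $U$ acts surjectively on $\coker\Phi$. By Theorem~\ref{thm:cone}, $\coker\Phi$ is therefore $U^nHF^+(K(r))$ for large $n$, and $\ker\Phi$ is the quotient by this submodule. Both are determined by $K(r)$.
\end{proof}
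\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Let $n(K)=\sum_s\dim R_s$, and let $\sigma(K)$ be the sum of the gradings of a homogeneous basis of $\bigoplus_sR_s$. Neither depends on a slope. Fix $r=p/q\neq0$ and write $f(t)=P(\bR)$. Then $f(1)=q\,n(K)$, and by Lemma~\ref{lem:shift}
\[f'(1)=q\,\sigma(K)+\sum_{s\in\Z}\left(q\Big(\frac{s^2}{r}-s\Big)+C_r\right)\dim R_s=q\left(\sigma(K)+\frac{2\beta(K)}{r}\right)+C_r\,n(K).\]
The second equality uses $\dim R_s=\dim R_{-s}$. So Lemma~\ref{lem:recover} shows that, if $K$ and $K'$ share $r$, then
\[\sigma(K)+\frac{2\beta(K)}{r}=\sigma(K')+\frac{2\beta(K')}{r}.\]
Two different values of $r$ give $\beta(K)=\beta(K')$, and the genus bound follows from \eqref{eq:genus} applied to $K'$. If one of the shared slopes is $0$, then $g(K')=g(K)$ by \cite[Corollary~8.3]{Gabai}, and the bound follows from \eqref{eq:genus} applied to $K$.
\end{proof}

\subsection{Slope lengths and special curves}
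Let $L$ be a non-trivial knot. The {\em outer piece} $X$ of $E(L)$ is the JSJ piece containing $\partial E(L)$. Exactly one of the following holds \cite[Theorem~4.18]{Budney}.
\begin{enumerate}
\item[(H)] $X$ is hyperbolic.
\item[(S)] $L$ is the $(a,b)$-torus knot or an $(a,b)$-cable, with $b\geq2$. The piece $X$ is $E(L)$ or a cable space, and its regular fibres have slope $ab$ on $\partial E(L)$.
\item[(C)] $L$ is a connected sum of $k\geq2$ prime knots. The piece $X$ is the product of $S^1$ and a planar surface with $k+1$ boundary components, and its complement consists of the exteriors of the summands. Its fibres are meridians of $L$ and of each summand.
\end{enumerate}
Suppose that $g(L)\leq G$. In case (S), the genus formulae for torus knots and cables give $|a|,b\leq2G+1$. In case (C), each summand has genus at most $G$.

Choose a minimal genus Seifert surface $S$ for $L$ meeting the JSJ tori in as few curves as possible, and call such a surface {\em efficient}. Its intersection with each JSJ piece $Q$ is an essential surface, possibly empty, with no disc components. Consequently
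\begin{equation}\label{eq:chi}
0\leq-\chi(S\cap Q)\leq2G-1.
\end{equation}
If $Q$ is Seifert fibred, then each component of $S\cap Q$ is isotopic to a vertical or a horizontal surface \cite[Chapter~VI]{Jaco}. For hyperbolic pieces we use two theorems.
\begin{thm}[{\cite[Theorem~5.1]{Agol}}]\label{thm:agol}
Let $F$ be an essential surface in a finite-volume hyperbolic 3-manifold with an embedded horocusp. The boundary curves of $F$ at that cusp have total length at most $6|\chi(F)|$, where each is measured by the Euclidean length of its slope on the boundary of the horocusp.
\end{thm}
The {\em normalised length} of a slope is its Euclidean length divided by the square root of the area of the cusp torus. The following is a version of a theorem of Hodgson and Kerckhoff \cite{HK}.
\begin{thm}[{\cite[Theorem~5.17 and Corollary~6.13]{FPS}}]\label{thm:filling}
Fill one cusp of a finite-volume hyperbolic 3-manifold along a slope of normalised length $\hat\ell\geq7.823$. Then the result is hyperbolic, and the core of the filling is a geodesic of length less than $2\pi/(\hat\ell^{\,2}-28.78)$.
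\end{thm}
The next estimate is a normalised form of one in \cite{McCoyHyp}.
\begin{lem}\label{lem:length}
If $g(L)\leq G$ and the outer piece $X$ is hyperbolic, then the slope $p/q$ has normalised length at least $|p|/(7(2G-1))$ in $X$.
\end{lem}
\begin{proof}
Expand the cusp corresponding to $\partial E(L)$ until it touches itself. Every slope on the resulting torus has length at least $1$, so its area $\mathcal A$ is at least $\sqrt3/2$. By Theorem~\ref{thm:agol} and \eqref{eq:chi}, $\ell(\lambda)\leq6(2G-1)$. The slopes $p/q$ and $\lambda$ span a parallelogram of area $|p|\mathcal A$, so
\[\frac{\ell(p/q)}{\sqrt{\mathcal A}}\geq\frac{|p|\sqrt{\mathcal A}}{\ell(\lambda)}\geq\frac{|p|}{7(2G-1)}.\qedhere\]
\end{proof}
Given $\varepsilon>0$ and $M\geq6$, call a curve {\em $(\varepsilon,M)$-special} if it is a simple closed geodesic of length less than $\varepsilon$ in a hyperbolic JSJ piece, or an exceptional fibre of order greater than $M$ in a Seifert fibred JSJ piece.
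\begin{lem}\label{lem:jsj}
Fix $G$, $q$, $\varepsilon>0$ and $M\geq\max(6,q)$. There is $N$ such that the following holds for every non-trivial knot $L$ with $g(L)\leq G$ and every $r=p/q$ with $|p|\geq N$.

The manifold $L(r)$ is irreducible. Its JSJ pieces are the filled outer piece $X(r)$ and the remaining pieces of $E(L)$, except that $X(r)=T^2\times I$ is omitted when $q=1$ and $L$ has exactly two summands. If $L$ is prime, then the core is $(\varepsilon,M)$-special. If $L$ is composite, then $X(r)$ contains no $(\varepsilon,M)$-special curve.
\end{lem}
\begin{proof}
In case (H), Lemma~\ref{lem:length} and Theorem~\ref{thm:filling} show that $X(r)$ is hyperbolic with core shorter than $\varepsilon$, once $|p|$ is large in terms of $G$ and $\varepsilon$. In case (S), the fibration extends over $X(r)$ and the core is a fibre of order $|p-qab|\geq|p|-q(2G+1)^2$, which eventually exceeds $M$. In case (C), the fibration extends and the core is a fibre of order $q$, all other fibres being regular.

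Apart from the stated exception, $X(r)$ is irreducible with incompressible or empty boundary. When it is Seifert fibred, its base orbifold is hyperbolic, so its fibration is unique. That fibration extends the one on $X$, and hence does not match the fibration of any adjacent piece. So the JSJ decomposition is as claimed.

In the exceptional case, $L(p)$ is the union of the exteriors of two prime knots, glued so that $\mu_1=\mu_2$ and $p\mu_1+\lambda_1+\lambda_2=0$. Their common boundary is a JSJ torus unless both summands are of type (S) and their fibres match. This would require $p=a_1b_1+a_2b_2$, which is impossible for $|p|>2(2G+1)^2$.
\end{proof}
The core is homologically non-trivial when $|p|>1$. In contrast, special curves in the exterior of a knot of bounded genus are null-homologous. The area argument below is standard; compare \cite{CalegariGordon}.
\begin{lem}\label{lem:null}
For each $G\geq1$ there is $\varepsilon_G>0$ with the following property. If $J$ is a non-trivial knot with $g(J)\leq G$, and if $\varepsilon\leq\varepsilon_G$ and $M\geq6(2G-1)$, then every $(\varepsilon,M)$-special curve $c\subseteq E(J)$ is null-homologous in $E(J)$.
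\end{lem}
\begin{proof}
Let $Q$ be the piece containing $c$, let $S$ be an efficient Seifert surface and let $F=S\cap Q$. We must show that the algebraic intersection number $c\cdot F$ is zero.

Suppose that $Q$ is Seifert fibred and that $c$ has order $m>M$. The base orbifold of $Q$ has Euler characteristic at most $-1/6$. A horizontal component of $F$ would cover this orbifold with degree at least $m$, giving $-\chi(F)\geq m/6>2G-1$. This contradicts \eqref{eq:chi}. So all components of $F$ are vertical, and $c\cdot F=0$.

Suppose that $Q$ is hyperbolic. Choose $R$ with $\cosh R-1>2G-1$. If $\varepsilon_G$ is small enough in terms of $R$, then $c$ has an embedded tube of radius $R+1$ \cite{Meyerhoff}. Use cylindrical coordinates on this tube, with radial coordinate $\rho$ and angle $\theta$. Take a smooth function $\phi(\rho)\in[0,1]$ that equals $1$ on $[0,R]$ and vanishes near $R+1$. Then
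\[\omega=\frac{\phi(\rho)\sinh\rho\;d\rho\wedge d\theta}{2\pi\int_0^{R+1}\phi(\rho)\sinh\rho\,d\rho}\]
is a closed, compactly supported form Poincar\'e dual to $c$. Its pointwise norm is at most $1/(2\pi(\cosh R-1))$. Straightening an ideal triangulation of $F$ gives a properly homotopic surface of area $2\pi|\chi(F)|$. Integrating $\omega$ over this surface gives
\[|c\cdot F|\leq\frac{2G-1}{\cosh R-1}<1.\qedhere\]
\end{proof}

\subsection{Integer surgeries on composite knots}
The core of a surgery on a composite knot is not special, so it has to be located in another way.
\begin{lem}\label{lem:composite}
Let $K$ be a composite knot and let $G\geq g(K)$. For all but finitely many integers $p$, the only composite knot $K'$ with $g(K')\leq G$ and $K'(p)\cong K(p)$ is $K$.
\end{lem}
\begin{proof}
Take $|p|\geq2$ large enough for Lemma~\ref{lem:jsj} to apply. Identify $K(p)$ and $K'(p)$ with one oriented manifold $Y$ so that their JSJ decompositions agree. Since $H_1(Y)$ is finite, the graph dual to this decomposition is a tree.

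The knot $K$ determines a point $x$ of the tree. If $K$ has $k\geq3$ summands, then $x$ is the vertex given by the filled outer piece, which is the product of $S^1$ and a planar surface with $k$ boundary components. If $k=2$, then $x$ is the midpoint of the edge between the two summand exteriors. In both cases the branches of the tree at $x$ correspond to the exteriors of the summands of $K$. The core of $K(p)$ is isotopic to a meridian of $K$, and hence to a meridian of any summand. Define $x'$ in the same way using $K'$.

If $x=x'$, then a summand exterior of $K$ coincides with a summand exterior of $K'$. Their meridians agree by \cite{GordonLuecke}. So the two cores are isotopic in $Y$, and $K=K'$.

It remains to bound $|p|$ when $x\neq x'$. Let $E(J)$ be the summand exterior of $K$ corresponding to the branch at $x$ that contains $x'$. Let $E(J')$ be the summand exterior of $K'$ corresponding to the branch at $x'$ that contains $x$. Write $T=\partial E(J)$ and $T'=\partial E(J')$.

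Suppose that $T$ and $T'$ give the same edge. Then $x$ and $x'$ are distinct points of this closed edge, so at least one of them is a vertex. If $x$ is a vertex, then it is the outer piece of $E(J')$, which is therefore of type (C). This contradicts the primeness of $J'$. In the same way, if $x'$ is a vertex then $J$ is not prime.

So $T$ and $T'$ give different edges, and the outer piece $Q$ of $E(J)$ lies strictly between $x$ and $x'$. It follows that $Q$ is a JSJ piece of $E(J')$, and that $Z=Y\setminus\operatorname{int}E(J)$ lies in the interior of $E(J')$. As $J$ is prime and $Q$ has at least two boundary components, $Q$ is hyperbolic or a cable space.

Let $\mu,\lambda\subseteq T$ be the meridian and longitude of $J$. The longitudes of the other summands of $K$ bound in $Z$, so the kernel of $H_1(T)\to H_1(Z)$ is generated by $p\mu+\lambda$. Let $S$ be an efficient Seifert surface for $J'$. The curves $S\cap T$ bound $S\cap Z$, so they represent $e(p\mu+\lambda)$ for some $e\in\Z$. The curve $\mu$ generates $H_1(Y)\neq0$, so it is non-zero in $H_1(E(J'))$. Thus $\mu\cdot S\neq0$, and $e\neq0$. We conclude that $S\cap Q$ has a component $F$ with boundary slope $p$ on $T$, and $|\chi(F)|\leq2G-1$ by \eqref{eq:chi}.

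If $Q$ is hyperbolic, then Theorem~\ref{thm:agol} bounds the length of the slope $p$ on a fixed horocusp of $Q$. If $Q$ is an $(a,b)$-cable space and $p\neq ab$, then $F$ is horizontal of degree at least $|p-ab|$, so $|p-ab|/2\leq2G-1$. There are finitely many choices for the summand $J$ of $K$. In both cases, therefore, $|p|$ is bounded in terms of $K$ and $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}, Theorem~\ref{thm:main} and Corollary~\ref{cor:families}}
Slopes with large denominators are covered by a theorem of Sorya.
\begin{thm}[\cite{Sorya}]\label{thm:sorya}
For each knot $K$, every slope $p/q$ with $q$ sufficiently large is characterising. If $K$ is composite, then every slope with $q\geq2$ is characterising.
\end{thm}
\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
We may assume that $G\geq g(K)$. All slopes are characterising for the unknot \cite{KMOS}, so we need only consider non-trivial knots. By Theorem~\ref{thm:sorya}, it suffices to fix $q$ and to treat $r=p/q$ with $|p|$ large in terms of $K$, $G$ and $q$.

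Choose $\varepsilon\leq\varepsilon_G$ and $M\geq\max(6(2G-1),q)$ so that $E(K)$ has no $(\varepsilon,M)$-special curves. If the outer piece of $E(K)$ is hyperbolic, decrease $\varepsilon$ so that, in all but finitely many of its fillings, no simple closed geodesic other than the core is shorter than $\varepsilon$. This is possible by Thurston's hyperbolic Dehn surgery theorem (see \cite[Theorem~2.1]{Lackenby}). From now on, special means $(\varepsilon,M)$-special. By Lemma~\ref{lem:jsj}, for large $|p|$ the manifold $K(r)$ has no special curve if $K$ is composite, and its core $c$ is its only special curve if $K$ is prime.

Suppose that $g(K')\leq G$ and that $h\colon K(r)\to K'(r)$ is an orientation-preserving homeomorphism. Lemma~\ref{lem:jsj} applies to $K'$ with the same lower bound on $|p|$. The JSJ decomposition is unique up to isotopy, hyperbolic pieces satisfy Mostow rigidity, and all the Seifert fibred pieces have hyperbolic base orbifolds and hence unique fibrations. So we may replace $h$ by a homotopic homeomorphism that takes the special curves of $K(r)$ bijectively to those of $K'(r)$. There are three cases.

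If $K'$ is prime, then its core $c'$ is special. So $K$ is prime and $h(c)=c'$. Hence $K=K'$.

Suppose that $K'$ is composite and $K$ is prime. Then $h(c)$ is special, so by Lemma~\ref{lem:jsj} it is a special curve in the exterior of a summand $J'$ of $K'$. Since $g(J')\leq G$, Lemma~\ref{lem:null} shows that $h(c)$ is null-homologous. But $c$ generates $H_1(K(r))=\Z/p$, so this case does not occur for $|p|\geq2$.

If both knots are composite, then $K=K'$ by Theorem~\ref{thm:sorya} when $q\geq2$, and by Lemma~\ref{lem:composite} when $q=1$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G=1+\sqrt{\beta(K)}$, and let $\mathcal F(K)$ be the set of slopes that $K$ shares with other knots of genus at most $G$. This set is finite by Theorem~\ref{thm:bounded}. If $K'\neq K$ shares two slopes with $K$, then $g(K')\leq G$ by Theorem~\ref{thm:genus}. So every slope that it shares with $K$ belongs to $\mathcal F(K)$.
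\end{proof}
\begin{proof}[Proof of Corollary~\ref{cor:families}]
By Theorem~\ref{thm:genus}, each $K'\in\mathcal K$ has genus at most $G=1+\sqrt{\beta(K)}$.

For (i), note that one of the two slopes is non-zero. Lemma~\ref{lem:recover} then bounds the dimensions and gradings of the spaces $R_s$ of $K'$, and hence the integers $V_s$ for $|s|\leq G+2$, uniformly over $\mathcal K$. The quotient map $A_s^+\to A_{s+1}^+$ has kernel $C\{i<0,\,j=s\}$ and induces a surjection $T_s\to T_{s+1}$. So the homology of $C\{i<0,\,j=s\}$ has bounded dimension and gradings for $|s|\leq G+1$. Multiplication by $U$ embeds $C\{i<0,\,j=s\}$ in $C\{i<0,\,j=s-1\}$, and the quotient has homology $\widehat{HFK}(K',s)[-2]$. Thus $\widehat{HFK}(K',s)$ has bounded dimension and gradings for $|s|\leq G$, and it vanishes for all other $s$.

For (ii), let $r=p/q$ be a shared slope with $|p|\geq55(2G-1)$, and let $K'\in\mathcal K$ be hyperbolic. By Lemma~\ref{lem:length}, the normalised length of $r$ in $E(K')$ is at least $55/7>7.823$. By Theorem~\ref{thm:filling}, $K(r)\cong K'(r)$ is hyperbolic, and $E(K')$ is the exterior of a closed geodesic of length less than $1/5$ in $K(r)$. There are only finitely many such geodesics, and each determines at most one knot by \cite{GordonLuecke}.
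\end{proof}

\end{document}
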